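\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ee}{\mathrm e}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SR}{\operatorname{SR}}

\title{\textbf{The Optimal Temperature Exponent in the Thermal Area Law}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the optimal power of the inverse temperature $\beta$ in the thermal area law. For the Gibbs state of a finite-range quantum spin Hamiltonian on a box of any dimension, the mutual information between an arbitrary region $A$ and its complement is at most $C\sqrt\beta\,|\partial A|$. Explicit examples attain this bound up to a power of $\log\beta$. The optimal exponent is therefore $1/2$, which settles a problem left open by Kuwahara, Alhambra and Anshu, who obtained $2/3$. We also improve the known bounds on the entanglement of purification and on the bond dimension of one-dimensional Gibbs states. The proof carries the block dyadic expansion and truncation of Li and Zhang over to the Dyson series, and combines it with a self-improving Chebyshev approximation of the relative modular operator.
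\end{abstract}

\section{Introduction}\label{sec:intro}

Tensor network methods simulate a quantum lattice system in thermal equilibrium by compressing its Gibbs state across spatial cuts \cite{Hastings,MSVC}. How far the state can be compressed depends on the amount of correlation between the two sides of a cut. An area law bounds this amount by the size of the cut, independently of the enclosed volume \cite{Alhambra,ECP}. At a fixed temperature such a law always holds. At low temperature, where simulation is hardest, its usefulness depends on how fast the prefactor grows.

Let $\Lambda\subset\Z^d$ be a finite box with a copy of $\C^q$ at each site. We consider
\begin{equation}\label{eq:H}
H=\sum_{x\in\Lambda}h_x,\qquad \rho=\frac{\ee^{-\beta H}}{Z},\qquad Z=\tr \ee^{-\beta H},
\end{equation}
where $h_x$ is self-adjoint, $\|h_x\|\le1$, and $h_x$ acts on the sites within distance $R\ge1$ of $x$. Let $A$ be a nonempty proper subset of $\Lambda$, let $B=\Lambda\setminus A$, and let $|\partial A|$ be the number of nearest-neighbor edges joining $A$ to $B$. The total correlation across the cut is measured by the mutual information
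\[
I(A:B)=S(\rho_A)+S(\rho_B)-S(\rho),
\]
where $S$ is the von Neumann entropy and $\rho_A,\rho_B$ are the marginals of $\rho$.

One is thus led to ask for the infimum $\gamma_c$ of the exponents $\gamma$ such that
\begin{equation}\label{eq:question}
I(A:B)\le C\beta^{\gamma}|\partial A|,\qquad \beta\ge1,
\end{equation}
holds for all these systems, with $C$ depending only on $d,R,q$ and $\gamma$. Wolf, Verstraete, Hastings and Cirac \cite{WVHC} proved \eqref{eq:question} with $\gamma=1$. Kuwahara, Alhambra and Anshu \cite{KAA} reached $\gamma=2/3$ up to logarithmic factors. They noted that the chains of Gottesman and Hastings \cite{GH} force $\gamma_c\ge1/5$, and left the value of $\gamma_c$ open; see also \cite{Alhambra}. The recent chains of \cite{ABHHT} have $n$ sites, gap of order $n^{-2}$ and entanglement of order $n$, so that taking $\beta\asymp n^3$ gives $\gamma_c\ge1/3$.

Two neighboring compression problems have recently been solved up to logarithmic factors. Mackay, Kim, Van Vu and Kuwahara \cite{MKVK} approximate the real-time propagator of a chain to accuracy $\epsilon$ with bond dimension $\exp\widetilde O(t+\sqrt{\log(n/\epsilon)})$. Kuwahara \cite{Kuwahara} finds the Schmidt rank needed to approximate gapped ground states to high accuracy. To our knowledge, the thermal exponent $2/3$ has not been improved.

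We show that $\gamma_c=1/2$. The upper bound has no logarithmic factor, holds for regions of arbitrary shape, and takes the form of an operator inequality.

\begin{theorem}\label{thm:1}
There is a constant $C=C(d,R,q)$ with the following property. For every system \eqref{eq:H}, every $\beta\ge1$ and every $A$ as above, there are density matrices $\sigma_A$ on $A$ and $\sigma_B$ on $B$ such that
\[
\rho\le \ee^{C\sqrt\beta\,|\partial A|}\,\sigma_A\otimes\sigma_B .
\]
In particular,
\[
I(A:B)\le C\sqrt\beta\,|\partial A|.
\]
\end{theorem}

The main tool comes from approximation theory. Li and Zhang \cite{LZ} sharpened a theorem of Cohen and DeVore \cite{CD} on Kolmogorov widths of holomorphic images. They split each argument of a localized multilinear Taylor expansion into dyadic increments, and keep a block of dimension $D$ and amplitude $a$ when $a/D$ is large. The outcome is controlled by a sum $\sum D^{1-p}a^p$. We apply this scheme to the Dyson series, which is the Taylor expansion of the propagator in the couplings across a cut, with Schmidt rank in place of dimension. One cut gives an algebraic rate. We use many nested cuts, as in the ground-state arguments of \cite{AKLV,ALV}, and find that their errors multiply while their ranks add. This yields Lemma~\ref{lem:short}, an imaginary-time counterpart of the estimate of \cite{MKVK}, in Schatten norms and without logarithmic losses.

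To pass from short times to time $\beta$ we use the random-walk expansion in Chebyshev polynomials, as in \cite{KAA}. The difference is that we apply it to the relative modular operator of $\rho$ and its best product majorant. The resulting inequality bounds the correlation in terms of its own cube root. Improving an extremal product state in this way is analogous to the overlap argument of \cite{ALV}.

The exponent in Theorem~\ref{thm:1} cannot be lowered in any dimension.

\begin{theorem}\label{thm:2}
There are absolute constants $q,R,\beta_0$ and $c>0$ such that, for every $d\ge1$ and $\beta\ge\beta_0$, some system \eqref{eq:H} and some half box $A$ satisfy
\[
I(A:B)\ge \frac{c\sqrt\beta}{(\log\beta)^{9/2}}\,|\partial A| .
\]
The cross section of the box can be prescribed arbitrarily.
\end{theorem}

The method also controls entanglement and low-rank approximation. Let $\SR_A(K)$ be the least number of products $U\otimes V$, with $U$ acting on $A$ and $V$ on $B$, whose sum is $K$. Consider the Schmidt decomposition
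\begin{equation}\label{eq:schmidt}
\rho^{1/2}=\sum_{j\ge1}s_j\,U_j\otimes V_j,\qquad s_1\ge s_2\ge\dots\ge0,\qquad\sum_j s_j^2=1,
\end{equation}
where $(U_j)$ and $(V_j)$ are orthonormal for the Hilbert--Schmidt norm $\|\cdot\|_2$. Let $\mathcal E_\alpha$ be the R\'enyi entropy of order $\alpha$ of $(s_j^2)$. It is the entanglement entropy of the canonical purification of $\rho$. In particular, $\mathcal E_1$ dominates the entanglement of purification and the entanglement of formation \cite{THLD}.

\begin{theorem}\label{thm:3}
In the setting of Theorem~\ref{thm:1}, with $C=C(d,R,q)$,
\[
\mathcal E_\alpha\le C\big(\sqrt{\beta/\alpha}+1/\alpha\big)|\partial A|,\qquad 0<\alpha\le1 .
\]
Moreover, let $0<\epsilon<1$ and $L=\log(3/\epsilon)/|\partial A|$. Then there is an operator $K$ with
\[
\|\rho^{1/2}-K\|_2\le\epsilon,\qquad
\log\SR_A(K)\le C\big(\sqrt\beta+(\beta L)^{1/3}+\sqrt L\,\big)|\partial A| .
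\]
\end{theorem}

\begin{theorem}\label{thm:4}
Let $\Lambda$ be a chain of $n\ge2$ sites, $\beta\ge1$ and $0<\epsilon<1$. There is a positive semidefinite matrix product operator within $\epsilon$ of $\rho$ in trace norm whose bond dimension $D$ satisfies
\[
\log D\le C(R,q)\Big(\sqrt\beta+\big(\beta\log(n/\epsilon)\big)^{1/3}+\sqrt{\log(n/\epsilon)}\Big).
\]
\end{theorem}

The corresponding bound of \cite{KAA} is $\log D=\widetilde O(\beta^{2/3}+\sqrt{\beta\log(n/\epsilon)})$. At inverse polynomial accuracy, Theorem~\ref{thm:4} extends the range of polynomial bond dimension from $\beta$ of order about $\log n$ to $\beta=O(\log^2n)$.

Section~\ref{sec:prelim} collects notation and three elementary lemmas. We prove Theorem~\ref{thm:1} in Section~\ref{sec:upper} and build the examples of Theorem~\ref{thm:2} in Section~\ref{sec:lower}. Theorems~\ref{thm:3} and~\ref{thm:4} are deduced in Section~\ref{sec:rank}, and Section~\ref{sec:conclusion} records what remains open.

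\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We abbreviate $\Gamma:=|\partial A|\ge1$. Distances in $\Z^d$ are taken in the $\ell_1$ norm, and $N(x):=\{y\in\Lambda:|y-x|\le R\}$. The constants $C,C_0,C_1,\dots$ depend only on $d,R,q$, and $C$ may change from line to line. In Section~\ref{sec:lower} all constants are absolute. Logarithms are natural. We write $\|\cdot\|_p$ for the Schatten norm and $\|\cdot\|=\|\cdot\|_\infty$. H\"older's inequality states that $\|K_1\cdots K_m\|_p\le\prod_j\|K_j\|_{p_j}$ when $\sum_j1/p_j=1/p\le1$.

\subsection{Schmidt rank and product majorants}

The Schmidt rank $\SR_A$ is a matrix rank, so it is subadditive and lower semicontinuous. It does not increase under multiplication by a product $U\otimes V$. Expanding in matrix units on $A\triangle A'$ gives
\begin{equation}\label{eq:move}
\SR_A(K)\le q^{2|A\triangle A'|}\SR_{A'}(K).
\end{equation}
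By the Eckart--Young theorem, the coefficients in \eqref{eq:schmidt} satisfy
\begin{equation}\label{eq:tail}
\varepsilon(N):=\Big(\sum_{j>N}s_j^2\Big)^{1/2}=\min\big\{\|\rho^{1/2}-K\|_2:\SR_A(K)\le N\big\}.
\end{equation}

Let $M$ be the least real number such that $\rho\le\ee^M\sigma_A\otimes\sigma_B$ for some density matrices $\sigma_A,\sigma_B$. This is the max-relative entropy \cite{Datta} from $\rho$ to the product states. The minimum exists by compactness, and $M\ge0$. The minimizer $\sigma=\sigma_A\otimes\sigma_B$ is invertible because $\rho$ is. Positivity of relative entropy and operator monotonicity of the logarithm give
\begin{equation}\label{eq:IM}
I(A:B)\le\tr\rho\,(\log\rho-\log\sigma)\le M .
\end{equation}

\begin{lemma}\label{lem:majorant}
We have $M\le3\log\sum_js_j^{2/3}$.
\end{lemma}

\begin{proof}
Put $\Sigma=\sum_js_j^{2/3}$. For any vector $\xi$, the Cauchy--Schwarz inequality gives
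\[
\|\rho^{1/2}\xi\|^2\le\Sigma\sum_js_j^{4/3}\|(U_j\otimes V_j)\xi\|^2 .
\]
Hence
\[
\rho\le\Sigma\sum_js_j^{4/3}\,U_j^*U_j\otimes V_j^*V_j
\le\Sigma\Big(\sum_js_j^{2/3}U_j^*U_j\Big)\otimes\Big(\sum_js_j^{2/3}V_j^*V_j\Big).
\]
Both factors in parentheses are positive semidefinite with trace $\Sigma$.
\end{proof}

\subsection{Chebyshev approximation on the half line}

The polynomial in the next lemma is the classical one on $[-1,1]$; see \cite{Carne,SV}. We need its error on the whole half line.

\begin{lemma}\label{lem:cheb}
For integers $m,n\ge1$ there is a polynomial $P(x)=\sum_jp_jx^j$ of degree at most $\min\{m,n\}$ such that $\sum_j|p_j|\le\ee^m$ and
\[
|x^n-P(x)|^2\le2\ee^{-m^2/(2n)}(1+x^{4n}),\qquad x\ge0 .
\]
\end{lemma}

\begin{proof}
Let $T_j$ be the Chebyshev polynomials and $W$ a sum of $n$ independent random signs. Since $T_j(\cosh\theta)=\cosh j\theta$, we have the polynomial identity $x^n=\mathbb E\,T_{|W|}(x)$. Set
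\[
P(x):=\mathbb E\big[T_{|W|}(x)\mathbf 1_{|W|\le m}\big].
\]
By the recurrence $T_{j+1}=2xT_j-T_{j-1}$, the absolute values of the coefficients of $T_j$ sum to at most $\ee^j$. This gives the bound on $\sum_j|p_j|$. The Cauchy--Schwarz and Hoeffding inequalities give
\[
|x^n-P(x)|^2\le\mathbb P(|W|>m)\,\mathbb E\,T_{|W|}(x)^2\le2\ee^{-m^2/(2n)}\,\mathbb E\,T_{|W|}(x)^2 .
\]
For $0\le x\le1$ the last expectation is at most $1$. For $x=\cosh\theta$ it is at most $\mathbb E\cosh(2\theta W)=(2x^2-1)^n\le x^{4n}$.
\end{proof}

\subsection{Nested cuts around an arbitrary region}

\begin{lemma}\label{lem:cuts}
For every integer $\ell\ge1$ there are subsets $A_1\supset\dots\supset A_\ell$ of $\Lambda$ with the following properties, where $E_i$ is the set of $x\in\Lambda$ such that $N(x)$ meets both $A_i$ and $\Lambda\setminus A_i$.
\begin{enumerate}[label=(\roman*)]
\item $|A_i\triangle A|\le C_0\ell\Gamma$ and $|E_i|\le C_0\Gamma$.
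\item If $x\in E_i$, $y\in E_j$ and $i\ne j$, then $|x-y|>6R$.
\item If $y\in E_j$, then $N(y)\subset A_i$ for $i<j$, and $N(y)\cap A_i=\emptyset$ for $i>j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend $\mathbf 1_A$ by reflection to a periodic function $\chi$ on $\Z^d$, whose period cell consists of $2^d$ mirror copies of $\Lambda$. Its total variation over a period is $2^d\Gamma$. Let $w=72R\ell$, and let $f(x)$ be the mean of $\chi$ over $x+\{-w,\dots,w\}^d$. Since $f$ is an average of translates of $\chi$,
\[
|f(x)-f(y)|\le\frac{|x-y|}w,\qquad
\sum_{\text{edges }xy\text{ of }\Lambda}|f(x)-f(y)|\le2^d\Gamma,\qquad
\sum_{x\in\Lambda}|f(x)-\chi(x)|\le2^ddw\Gamma .
\]
Put $A(t)=\{x\in\Lambda:f(x)>t\}$. The middle sum equals $\int_0^1|\partial A(t)|\,dt$. Divide $[\frac14,\frac34]$ into $4\ell$ equal intervals and keep every second one. At least $\ell$ of these $2\ell$ intervals contain a point $t$ with $|\partial A(t)|\le2^{d+3}\Gamma$. We thus obtain such points $t_1<\dots<t_\ell$ with gaps at least $1/(8\ell)=9R/w$. Set $A_i=A(t_i)$.

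On $A_i\triangle A$ we have $|f-\chi|\ge1/4$. If $x\in E_i$, the connected set $N(x)$ contains an edge of $\partial A_i$. These two facts give (i). For $x\in E_i$ we have $|f(x)-t_i|\le R/w$, and $|f-t_i|\le2R/w$ on $N(x)$. Comparing with the gaps between the $t_i$ gives (ii) and (iii).
\end{proof}

\section{Proof of Theorem \ref{thm:1}}\label{sec:upper}

\subsection{Block truncation along several cuts}

The selection rule below is that of the block truncation lemma of \cite{LZ}, with $p=2/3$. The new feature is that a term is discarded only when it is rejected at all $\ell$ cuts.

\begin{lemma}\label{lem:trunc}
Let $A_1,\dots,A_\ell\subset\Lambda$, and let $\|\cdot\|_*$ be a norm on operators. For $1\le i\le\ell$, let $\mathcal L_i$ be a countable set with numbers $D_\lambda\ge1$ and $a_\lambda\ge0$ attached to its elements. Let $F=\sum F_{\lambda_1,\dots,\lambda_\ell}$, the sum being over $\mathcal L_1\times\dots\times\mathcal L_\ell$. Assume that
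\begin{enumerate}[label=(\roman*)]
\item $\|F_{\lambda_1,\dots,\lambda_\ell}\|_*\le\Theta\, a_{\lambda_1}\cdots a_{\lambda_\ell}$;
\item for each $i$, each $\lambda_i\in\mathcal L_i$ and all finite sets $\mathcal J_j\subset\mathcal L_j$, $j\ne i$, the sum of $F_{\lambda_1,\dots,\lambda_\ell}$ over $\prod_{j\ne i}\mathcal J_j$ has $\SR_{A_i}$ at most $D_{\lambda_i}$;
\item $\sum_{\lambda\in\mathcal L_i}D_\lambda^{1/3}a_\lambda^{2/3}\le\mathcal S$ for each $i$, where $0<\mathcal S<\infty$.
\end{enumerate}
Then for every $\eta>0$ there are operators $K_1,\dots,K_\ell$ with
\[
\SR_{A_i}(K_i)\le\mathcal S^3\eta^{-2},\qquad \Big\|F-\sum_{i=1}^\ell K_i\Big\|_*\le\Theta\,\eta^\ell .
\]
\end{lemma}

\begin{proof}
By (iii) we have $\sum_{\lambda\in\mathcal L_i}a_\lambda\le\mathcal S^{3/2}$, so the series for $F$ converges absolutely. Put $\delta=(\eta/\mathcal S)^3$, and call $\lambda$ retained if $a_\lambda>\delta D_\lambda$. Within each $\mathcal L_i$, condition (iii) gives
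\[
\sum_{\lambda\text{ retained}}D_\lambda\le\delta^{-2/3}\mathcal S=\mathcal S^3\eta^{-2},\qquad
\sum_{\lambda\text{ not retained}}a_\lambda\le\delta^{1/3}\mathcal S=\eta .
\]
Let $K_i$ be the sum of those terms in which $\lambda_i$ is retained and $\lambda_1,\dots,\lambda_{i-1}$ are not. For fixed $\lambda_i$, the other indices range over a product set. By (ii) and lower semicontinuity, their contribution has $\SR_{A_i}$ at most $D_{\lambda_i}$. This proves the rank bound. In $F-\sum_iK_i$ no index is retained, so (i) bounds its norm by $\Theta\eta^\ell$.
\end{proof}

\subsection{Dyadic expansion of the Dyson series}

\begin{lemma}\label{lem:short}
Let $\ell\ge1$ be an integer and $0<s\le\min\{1,\ell/\beta\}$. There is an operator $K$ with
\[
\SR_A(K)\le\ee^{C\ell\Gamma},\qquad\|\rho^s-K\|_{1/s}\le\ee^{-2\ell^2\Gamma}.
\]
\end{lemma}

\begin{proof}
Take $A_i$ and $E_i$ from Lemma~\ref{lem:cuts}, and let $E=E_1\cup\dots\cup E_\ell$. We construct an expansion of $\rho^s$ to which Lemma~\ref{lem:trunc} applies.

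\medskip\noindent\textbf{Step 1: Multilinear expansion.}
Set
\[
\tau=\frac{s\beta}{\ell}\le1,\qquad H_0=\sum_{x\notin E}h_x,\qquad v_x=-\tau h_x,\qquad v_x'=[\tau H_0,v_x]\quad(x\in E).
\]
Both $v_x$ and $v'_x$ act within distance $3R$ of $x$. Write $x\sim y$ if $|x-y|\le6R$, which includes $x=y$. If $x\not\sim y$, then $v_x,v_x'$ commute with $v_y,v_y'$. Fix constants $\Delta,\kappa\ge1$, depending only on $d,R,q$, such that each $x$ has at most $\Delta$ sites $y\sim x$, and $\|v_x'\|\le\kappa$, $q^{2|N(x)|}\le\kappa$.

The Dyson series for $\rho^s=Z^{-s}\ee^{-\ell\tau H}$ reads
\begin{equation}\label{eq:dyson}
\rho^s=\sum_{m\ge0}\ \sum_{x_1,\dots,x_m\in E}\ \int_{0<t_1<\dots<t_m<\ell}G\,dt_1\cdots dt_m,
\end{equation}
where $G$ is the time-ordered product
\[
G=Z^{-s}\,\ee^{-(\ell-t_m)\tau H_0}\,v_{x_m}\,\ee^{-(t_m-t_{m-1})\tau H_0}\cdots v_{x_1}\,\ee^{-t_1\tau H_0}.
\]
Let $Z_0=\tr\ee^{-\beta H_0}$, so that $Z_0\le\ee^{\beta|E|}Z$. The factor $\ee^{-u\tau H_0}$ has Schatten norm $Z_0^{u\tau/\beta}$ for the exponent $\beta/(u\tau)$. The reciprocals of these exponents add up to $s$. H\"older's inequality therefore gives
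\begin{equation}\label{eq:holder}
\|G\|_{1/s}\le(Z_0/Z)^s\le\ee^{\ell|E|}\le\Theta:=\ee^{C_0\ell^2\Gamma}.
\end{equation}
If $k$ of the factors $v_x$ are replaced by $v_x'$, the bound becomes $\kappa^k\Theta$.

\medskip\noindent\textbf{Step 2: Localization in time.}
The product $G$ can jump when two insertions at nearby sites exchange their order. We split the domain of integration into boxes on which this does not happen. Put $u_j=5\kappa\,2^{-2j/3}$, and fix an integer $J=J(d,R,q)\ge0$ such that
\begin{equation}\label{eq:J}
\Delta\sum_{j>J}u_j\le\frac13 .
\end{equation}
A \emph{cell} of level $j\ge J$ is a pair $(x,Q)$, where $x\in E$ and $Q=[k2^{-j},(k+1)2^{-j})\subset[0,\ell)$ with $k\in\Z$. For $j>J$, let $Q^*$ be the other half of the dyadic interval of level $j-1$ containing $Q$. We say that such a cell $(x,Q)$ \emph{leans on} $(y,Q')$ if $x\sim y$ and $Q'\subset Q^*$. A \emph{pattern} is a finite, possibly empty, set $\mathcal P$ of cells such that
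\begin{enumerate}[label=(P\arabic*)]
\item distinct cells $(x,Q),(y,Q')\in\mathcal P$ with $x\sim y$ have $Q\cap Q'=\emptyset$;
\item every cell of $\mathcal P$ of level greater than $J$ leans on a cell of $\mathcal P$.
\end{enumerate}

Consider insertions $(x_1,t_1),\dots,(x_m,t_m)$ with distinct times. Let $Q_k$ be the largest dyadic interval of length at most $2^{-J}$ that contains $t_k$ and contains no $t_l$ with $l\ne k$, $x_l\sim x_k$. Since dyadic intervals are nested or disjoint, the cells $(x_k,Q_k)$ satisfy (P1). If $|Q_k|<2^{-J}$, maximality gives some $t_l\in Q_k^*$ with $x_l\sim x_k$, and (P1) forces $Q_l\subset Q_k^*$. Hence the cells form a pattern.

Conversely, place one insertion in each cell of a pattern. By (P1) and (P2), the rule just described returns the same pattern. Thus \eqref{eq:dyson} can be rearranged as
\begin{equation}\label{eq:boxes}
\rho^s=\sum_{\mathcal P}\int_{\prod_{(x,Q)\in\mathcal P}Q}G_{\mathcal P}(\mathbf t)\,d\mathbf t,
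\end{equation}
where $G_{\mathcal P}$ is the time-ordered product with one factor $v_x$ for each cell.

For $\mathcal P'\subset\mathcal P$, let $G_{\mathcal P,\mathcal P'}$ be the same product with $v_x'$ in place of $v_x$ in the cells of $\mathcal P'$. By (P1), two times in the box can coincide only if the corresponding factors commute. So $G_{\mathcal P,\mathcal P'}$ is well defined and continuous on the whole box. As a function of the time $t_\omega$ of a cell $\omega\notin\mathcal P'$, it is piecewise $C^1$, with
\begin{equation}\label{eq:derivative}
\partial_{t_\omega}G_{\mathcal P,\mathcal P'}=G_{\mathcal P,\mathcal P'\cup\{\omega\}}.
\end{equation}

\medskip\noindent\textbf{Step 3: Dyadic blocks.}
For $r\ge0$, let $\mu_{Q,r}$ be the measure that puts mass $2^{-r}|Q|$ at the left endpoint of each of the $2^r$ equal subintervals of $Q$. Define
\[
g_{Q,0}=\mu_{Q,0},\qquad g_{Q,r}=\mu_{Q,r}-\mu_{Q,r-1}\quad(r\ge1).
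\]
The measure $g_{Q,r}$ is supported on $2^r$ points of $Q$. For $r\ge1$ and a continuous, piecewise $C^1$ function $\varphi$,
\begin{equation}\label{eq:increment}
\int\varphi\,dg_{Q,r}=2^{-r}|Q|\int_{Q^{(r)}}\varphi'(t)\,dt,
\end{equation}
where $Q^{(r)}$ is the union of the left halves of the $2^{r-1}$ equal subintervals of $Q$. In particular $|Q^{(r)}|\le1$.

By Lemma~\ref{lem:cuts}(ii), a pattern is the same thing as an $\ell$-tuple of patterns with sites in $E_1,\dots,E_\ell$, respectively. Let $\mathcal L_i$ consist of the pairs $\lambda=(\mathcal P,\mathbf r)$, where $\mathcal P$ is a pattern with sites in $E_i$ and $\mathbf r$ assigns an integer $r_\omega\ge0$ to each cell $\omega=(x,Q)\in\mathcal P$. Put
\[
g_\lambda=\bigotimes_{\omega\in\mathcal P}g_{Q,r_\omega},\qquad
D_\lambda=\prod_{\omega\in\mathcal P}\kappa\,2^{r_\omega},\qquad
a_\lambda=\prod_{\omega\in\mathcal P}\kappa\,2^{-r_\omega}|Q| .
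\]
For $\lambda_i=(\mathcal P_i,\mathbf r_i)\in\mathcal L_i$, define
\[
F_{\lambda_1,\dots,\lambda_\ell}=\int G_{\mathcal P_1\cup\dots\cup\mathcal P_\ell}\,dg_{\lambda_1}\cdots dg_{\lambda_\ell}.
\]
Apply \eqref{eq:increment} and \eqref{eq:derivative} successively in each cell with $r_\omega\ge1$, and then use \eqref{eq:holder}. This gives
\[
\|F_{\lambda_1,\dots,\lambda_\ell}\|_{1/s}\le\Theta\,a_{\lambda_1}\cdots a_{\lambda_\ell},
\]
which is condition (i) of Lemma~\ref{lem:trunc}. For a fixed pattern, the sum over $0\le r_\omega\le r$ telescopes to a Riemann sum of the Lipschitz function $G_{\mathcal P}$. Letting $r\to\infty$ and using \eqref{eq:boxes}, we obtain $\rho^s=\sum F_{\lambda_1,\dots,\lambda_\ell}$. Step 4 shows that this series converges absolutely.

To verify condition (ii), fix $i$ and $\lambda_i$. Write each $v_x$ occurring in $\mathcal P_i$ as a sum of at most $\kappa$ products across $A_i$, each supported in $N(x)$. Choose one of these products for every cell, and one point of the support of $g_{\lambda_i}$. There are at most $D_{\lambda_i}$ such choices.

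No term of $H_0$ crosses the cut at $A_i$, so each $\ee^{-u\tau H_0}$ is a product across it. By Lemma~\ref{lem:cuts}(iii), each choice therefore turns the integrand into a single product $G'\otimes G''$. Here $G'$ acts on $A_i$ and depends only on the insertions from $E_j$ with $j>i$, while $G''$ acts on $\Lambda\setminus A_i$ and depends only on those with $j<i$. Integration against the remaining measures and summation over $\prod_{j\ne i}\mathcal J_j$ act separately on $G'$ and $G''$. The result is still a single product, and (ii) follows.

\medskip\noindent\textbf{Step 4: Weighted summability.}
Give a cell of level $j$ the weight $u_j$, and a set of cells the product of their weights. For an interval $Q$ of level $j$,
\[
\sum_{r\ge0}(\kappa2^r)^{1/3}\big(\kappa2^{-r}|Q|\big)^{2/3}=\kappa|Q|^{2/3}\sum_{r\ge0}2^{-r/3}\le u_j .
\]
So $\sum_{\lambda\in\mathcal L_i}D_\lambda^{1/3}a_\lambda^{2/3}$ is at most the total weight of the patterns with sites in $E_i$.

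At most $\Delta$ cells of each level lean on a given cell. By \eqref{eq:J}, their total weight is at most $1/3$. Consider finite rooted trees of cells in which the children of each vertex are distinct cells leaning on it. Let $w_h$ be the supremum, over all roots, of the total weight of such trees of height at most $h$, the weight of the root being omitted. Then $w_0=1$ and $w_{h+1}\le\ee^{w_h/3}$. Hence $w_h\le2$ for all $h$.

Call two cells $(x,Q)$ and $(y,Q^*)$ with $x\sim y$ a \emph{couple}. In a given pattern, choose a maximal family of disjoint couples. For each remaining cell of level greater than $J$, choose as its parent a cell of the pattern on which it leans. The parent has strictly higher level or, by maximality, belongs to a chosen couple. Following parents thus always leads to a chosen couple.

Every pattern is consequently a disjoint union of components of two kinds: a single cell of level $J$, or a couple with a tree attached to each of its two cells. A pattern is determined by its set of components. So the total weight of patterns is at most the exponential of the total weight of possible components. There are $2^j\ell|E_i|$ cells of level $j$ with sites in $E_i$, and therefore
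\[
\sum_{\lambda\in\mathcal L_i}D_\lambda^{1/3}a_\lambda^{2/3}
\le\exp\Big(\ell|E_i|\Big[2^Ju_J+4\Delta\sum_{j>J}2^ju_j^2\Big]\Big)\le\mathcal S:=\ee^{C_1\ell\Gamma}.
\]
The series in brackets converges because $2^ju_j^2=25\kappa^22^{-j/3}$. This is condition (iii).

\medskip\noindent\textbf{Step 5: Truncation.}
Apply Lemma~\ref{lem:trunc} with $\eta=\ee^{-(C_0+2)\ell\Gamma}$, and put $K=\sum_iK_i$. The error is at most $\Theta\eta^\ell=\ee^{-2\ell^2\Gamma}$. By \eqref{eq:move} and Lemma~\ref{lem:cuts}(i),
\[
\SR_A(K)\le\ell\,q^{2C_0\ell\Gamma}\mathcal S^3\eta^{-2}\le\ee^{C\ell\Gamma}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:1}}

By \eqref{eq:IM}, it suffices to show that $M\le C\sqrt\beta\,\Gamma$. Fix a product state $\sigma$ with $\rho\le\ee^M\sigma$.

\medskip\noindent\textbf{Step 1: Low-rank approximation in terms of $M$.}
Let $\ell\ge1$ be an integer, and set
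\[
m=\ell^2\Gamma,\qquad n=\lceil\beta\ell\Gamma\rceil\le2\beta\ell\Gamma .
\]
On the Hilbert--Schmidt space, consider the positive self-adjoint map
\[
\mathcal X(O)=\rho^{1/(2n)}\,O\,\sigma^{-1/(2n)},
\]
which is a root of the relative modular operator \cite{Petz}. We have
\[
\mathcal X^j\sigma^{1/2}=\rho^{j/(2n)}\sigma^{1/2-j/(2n)},
\]
and in particular $\mathcal X^n\sigma^{1/2}=\rho^{1/2}$. Since $\sigma^{-1}\le\ee^M\rho^{-1}$, we also have
\[
\|\mathcal X^{2n}\sigma^{1/2}\|_2^2=\tr(\rho\,\sigma^{-1}\rho)\le\ee^M .
\]
Let $P$ be the polynomial of Lemma~\ref{lem:cheb}. The spectral theorem for $\mathcal X$ gives
\begin{equation}\label{eq:modular}
\|\rho^{1/2}-P(\mathcal X)\sigma^{1/2}\|_2^2\le2\ee^{-m^2/(2n)}(1+\ee^M)\le4\exp\Big(M-\frac{\ell^3\Gamma}{4\beta}\Big).
\end{equation}

For $1\le j\le\min\{m,n\}$, the number $s=j/(2n)$ is at most $\min\{1/2,\ell/\beta\}$. Let $K^{(j)}$ be the approximation of $\rho^s$ from Lemma~\ref{lem:short}, and let $K^{(0)}$ be the identity. Since $\tr\sigma=1$, H\"older's inequality gives
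\[
\|(\rho^s-K^{(j)})\sigma^{1/2-s}\|_2\le\ee^{-2\ell^2\Gamma}.
\]
Thus $K=\sum_jp_jK^{(j)}\sigma^{1/2-j/(2n)}$ differs from $P(\mathcal X)\sigma^{1/2}$ by at most $\ee^{m-2\ell^2\Gamma}=\ee^{-\ell^2\Gamma}$. Powers of $\sigma$ are products across $A$, so
\[
\SR_A(K)\le(m+1)\ee^{C\ell\Gamma}\le N_\ell:=\ee^{C_2\ell\Gamma}.
\]
Together with \eqref{eq:tail} and \eqref{eq:modular}, this proves
\begin{equation}\label{eq:key}
\varepsilon(N_\ell)\le2\exp\Big(\frac M2-\frac{\ell^3\Gamma}{8\beta}\Big)+\ee^{-\ell^2\Gamma},\qquad \ell\ge1 .
\end{equation}

\medskip\noindent\textbf{Step 2: Summing the Schmidt coefficients.}
Let $0<\alpha\le1/3$, and put
\[
\nu=\frac{C_2+1}{\alpha},\qquad
\ell_0=\Big\lceil\nu+4\sqrt{\nu\beta}+(8\beta M/\Gamma)^{1/3}\Big\rceil .
\]
For $\ell\ge\ell_0$ we have $M/2\le\ell^3\Gamma/(16\beta)$, $\ell^2/(16\beta)\ge\nu$ and $\ell\ge\nu$. Hence \eqref{eq:key} gives $\varepsilon(N_\ell)\le3\ee^{-\nu\ell\Gamma}$, and
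\[
\sum_{N_\ell<j\le N_{\ell+1}}s_j^{2\alpha}\le N_{\ell+1}\,\varepsilon(N_\ell)^{2\alpha}\le3\ee^{2C_2\ell\Gamma-2(C_2+1)\ell\Gamma}\le3\ee^{-2\ell}.
\]
These bounds add up to less than $1$. The indices $j\le N_{\ell_0}$ contribute at most $N_{\ell_0}$. Therefore
\begin{equation}\label{eq:renyi}
\log\sum_js_j^{2\alpha}\le\log(2N_{\ell_0})\le C\Gamma\Big(\frac1\alpha+\sqrt{\frac\beta\alpha}+\Big(\frac{\beta M}{\Gamma}\Big)^{1/3}\Big).
\end{equation}

\medskip\noindent\textbf{Step 3: Closing the estimate.}
Take $\alpha=1/3$ in \eqref{eq:renyi}. By Lemma~\ref{lem:majorant} and $\beta\ge1$,
\begin{equation}\label{eq:bootstrap}
\frac M\Gamma\le C\Big(\sqrt\beta+\Big(\frac{\beta M}\Gamma\Big)^{1/3}\Big).
\end{equation}
The finite number $y=M/(\sqrt\beta\,\Gamma)$ thus satisfies $y\le C(1+y^{1/3})$. It is therefore bounded in terms of $d,R,q$, which proves Theorem~\ref{thm:1}.\qed

\begin{remark}
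Inequality \eqref{eq:bootstrap} relates the three exponents of the introduction. It turns a bound $M\le C\beta^\gamma\Gamma$ with $\gamma\ge1/2$ into one with exponent $(1+\gamma)/3$. This map sends $1$ to $2/3$, and its fixed point is $1/2$.

The absence of logarithms is due to the dyadic blocks. The coefficients of $P$ require the accuracy $\ee^{-2\ell^2\Gamma}$, but each of the $\ell$ cuts has to supply only a factor $\ee^{-C\ell\Gamma}$. The algebraic rate of the block truncation provides this factor at rank $\ee^{O(\ell\Gamma)}$.
\end{remark}

\section{Proof of Theorem \ref{thm:2}}\label{sec:lower}

The example is a row of $k$ registers, each holding one of $k$ possible words. Neighboring registers are exchanged with a minus sign. This penalizes repeated words, so at low temperature the two halves of the row hold nearly complementary random sets of words. We first bound the energy of repetitions, and then realize the exchanges with bounded local dimension.

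\subsection{The energy of repeated words}

\begin{lemma}\label{lem:exchange}
Let $\pi_i$ exchange the factors $i$ and $i+1$ of $(\C^r)^{\otimes k}$. Then every vector $\chi$ satisfies
\[
\sum_{i=1}^{k-1}\|(1+\pi_i)\chi\|^2\ge\frac{k-1-r}{2k^2}\|\chi\|^2 .
\]
\end{lemma}

\begin{proof}
Let $\pi_{ij}$ exchange the factors $i$ and $j$. Let $e_{uv}$ be the sum over all factors of the matrix unit $|u\rangle\langle v|$. Then $0\le\sum_{u,v}e_{uv}e_{uv}^*=kr+2\sum_{i<j}\pi_{ij}$, and so
\[
\sum_{i<j}\|(1+\pi_{ij})\chi\|^2\ge k(k-1-r)\|\chi\|^2 .
\]
The unitary $-\pi_{ij}$ is a product of $2(j-i)-1$ unitaries $-\pi_l$, each occurring at most twice. Telescoping gives $\|(1+\pi_{ij})\chi\|\le2\sum_l\|(1+\pi_l)\chi\|$. Hence each of the at most $k^2/2$ terms on the left is at most $4k\sum_l\|(1+\pi_l)\chi\|^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:2}}

We begin with $d=1$. The construction uses clocks of Feynman--Kitaev type with a sweeping head \cite{GH,Irani,KSV}.

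\medskip\noindent\textbf{Step 1: Configurations.}
Let $b\ge6$ be even and $k=2^b$. The chain consists of $k$ blocks of $b$ sites. Each site carries a data bit, so each block holds one of $k$ words. For $1\le i<k$, \emph{window} $i$ is the union of blocks $i$ and $i+1$, with its sites numbered $1,\dots,2b$. Each window has its own \emph{controller}, written on two further tracks.

The \emph{head track} contains one of the strings
\[
\circ^{x}\,\mathsf r^{2b-x},\qquad \mathsf l^{x-1}{\rightarrow}\,\mathsf r^{2b-x},\qquad \mathsf l^{x-1}{\leftarrow}\,\mathsf r^{2b-x}\qquad(1\le x\le2b).
\]
In the last two cases the controller is \emph{working}, and we denote the strings by $(x,\rightarrow)$ and $(x,\leftarrow)$. The \emph{counter track} occupies the sites $1,\dots,b/2$. It contains one of the $b$ strings $(y,\rightarrow)$, $(y,\leftarrow)$ of that length, and we call $(1,\rightarrow)$ zero. We impose two more rules:
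\begin{enumerate}[label=(\alph*)]
\item if a head track begins with $\circ$, then its counter is zero;
\item at a site common to two windows, at least one of the two head symbols is $\circ$.
\end{enumerate}
By (b), the windows of working controllers are disjoint.

A configuration with all these properties is \emph{legal}. The admissible strings on a track are characterized by their end symbols and their adjacent pairs. So legality is a conjunction of rules on single sites and on adjacent sites. Each site lies in at most two windows, so the local dimension is at most an absolute constant $q$. We pad all sites to dimension $q$ with symbols that are declared illegal.

\medskip\noindent\textbf{Step 2: The Hamiltonian.}
A controller can make the following moves and their inverses, provided that the result is legal.
\begin{enumerate}[label=(M\arabic*)]
\item The last $\circ$ of the head track becomes $\mathsf r$, or becomes $\rightarrow$ if it is at site $1$.
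\item The head goes from $(x,\rightarrow)$ to $(x+1,\rightarrow)$. The data bits at $x$ and $x+1$ are exchanged, and the arrow of the counter is reversed if it is at site $x$.
\item The head goes from $(2b,\rightarrow)$ to $(2b,\leftarrow)$.
\item The head goes from $(x+1,\leftarrow)$ to $(x,\leftarrow)$. If $x<b/2$, the counter values $(x,\leftarrow)$ and $(x+1,\rightarrow)$ are interchanged.
\item The head goes from $(1,\leftarrow)$ to $(1,\rightarrow)$.
\end{enumerate}
One round trip of the head rotates the data of the window by one site. It also advances the counter by one step along the cycle
\[
(1,\rightarrow),\ (2,\rightarrow),\ \dots,\ (b/2,\rightarrow),\ (b/2,\leftarrow),\ \dots,\ (1,\leftarrow).
\]
The working states of a controller therefore form a single cycle of length $4b^2$, and going around it exchanges the two blocks. Its \emph{base point} is the state with head $(1,\rightarrow)$ and counter zero. The remaining $2b$ states form a path from the base point to the \emph{idle} state $\circ^{2b}$. We call (M5) with counter zero the \emph{closing move}. It is the edge of the cycle that returns to the base point.

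Each move reads and changes a bounded number of consecutive sites. For each move and position, fix an interval of bounded length that contains these sites and their neighbors. Take all pairs $\xi,\xi'$ of contents of this interval that obey the rules within it and are related by the move. For each pair, include the term
\[
(|\xi\rangle\mp|\xi'\rangle)(\langle\xi|\mp\langle\xi'|),
\]
with the plus sign for closing moves and the minus sign otherwise. Let $H$ be the sum of these terms and of the projections onto the violations of each rule.

Then $H\ge0$ has bounded range and bounded local terms. It preserves the spans of the legal and of the illegal configurations, and $H\ge1$ on the latter. Dividing $H$ by an absolute constant puts it in the form \eqref{eq:H}. This only rescales $\beta$, so we keep the present normalization.

\medskip\noindent\textbf{Step 3: Energy estimate.}
Define the \emph{logical words} of a legal configuration by running each working controller backward to its base point and then reading the blocks. In this basis, a legal vector is a function $\Psi$ from the legal controller configurations $\mathbf c$ to $(\C^k)^{\otimes k}$, and
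\begin{equation}\label{eq:form}
\langle\Psi,H\Psi\rangle=\sum_{\text{moves }\mathbf c\to\mathbf c'}\|\Psi(\mathbf c')-U_{\mathbf c\mathbf c'}\Psi(\mathbf c)\|^2 .
\end{equation}
Here $U_{\mathbf c\mathbf c'}=-\pi_i$ for a closing move of controller $i$, and $U_{\mathbf c\mathbf c'}=1$ otherwise. The constant function equal to the totally antisymmetric tensor has energy zero. Hence $Z\ge1$.

We now use comparison by paths \cite{DS}. Given $\mathbf c$ and $i$, bring those of the controllers $i-1,i,i+1$ that exist to their idle states, one at a time and without closing moves. This respects (b), since no $\circ$ is removed. Next, take controller $i$ to its base point, once around its cycle, and back to its idle state. Finally, restore the controllers by reversing the first stage.

This closed walk has $O(b^2)$ steps and uses each edge at most four times. It contains exactly one closing move, which belongs to controller $i$. So $\|(1+\pi_i)\Psi(\mathbf c)\|^2$ is at most $Cb^2$ times the sum of the terms of \eqref{eq:form} along the walk. A controller has at most $5b^2$ states, so a given edge occurs in the walks of at most $3(5b^2)^3$ pairs $(\mathbf c,i)$. Consequently,
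\[
\sum_{\mathbf c}\sum_{i=1}^{k-1}\|(1+\pi_i)\Psi(\mathbf c)\|^2\le Cb^8\langle\Psi,H\Psi\rangle .
\]

The multiset of logical words is conserved by $H$. Call a configuration \emph{bad} if it is illegal or has at most $15k/16$ distinct logical words. Applying Lemma~\ref{lem:exchange} to each multiset gives $H\ge c/(kb^8)$ on the invariant subspace spanned by the bad configurations. The whole space has dimension $q^{kb}$. Thus, if
\begin{equation}\label{eq:beta}
\beta\ge C_3k^2b^9
\end{equation}
with $C_3$ large enough, a measurement of $\rho$ in the configuration basis satisfies
\begin{equation}\label{eq:bad}
\mathbb P(\text{bad})\le q^{kb}\,\ee^{-c\beta/(kb^8)}\le\ee^{-k}.
\end{equation}

\medskip\noindent\textbf{Step 4: Mutual information.}
Let $A$ consist of the first $k/2$ blocks. Let $X$ be the set of logical words in blocks $1,\dots,k/2-1$, and $Y$ the set of those in blocks $k/2+2,\dots,k$. The windows meeting these blocks do not cross the cut. Hence $X$ is a function of the measurement outcome in $A$, and $Y$ of the outcome in $B$. We take the set to be empty if a rule is violated on the corresponding side. In all cases $|X|,|Y|\le k/2$.

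Let $\mathcal G$ be the event $|X\cup Y|\ge7k/8$. It holds whenever the configuration is not bad, so $\mathbb P(\mathcal G)\ge1/2$.

Let $\mathbb P_\otimes$ be the product of the laws of $X$ and $Y$. By \eqref{eq:form}, every relabeling of the $k$ logical words commutes with $H$ on the legal subspace. So, conditionally on legality and on $|Y|$, the set $Y$ is uniformly distributed.

Fix $X$ and enlarge it to a set $X'$ of size $k/2$. The event $\mathcal G$ requires $|Y\setminus X'|\ge3k/8$. For a uniform $Y$ of any given size at most $k/2$, the mean of $|Y\setminus X'|$ is at most $k/4$. Hoeffding's inequality for sampling without replacement \cite{Hoeffding} bounds the probability of this deviation by $\exp(-2(k/8)^2/(k/2))=\ee^{-k/16}$. With \eqref{eq:bad}, we get $\mathbb P_\otimes(\mathcal G)\le2\ee^{-k/16}$. The data processing inequality now gives
\[
I(A:B)\ge I(X:Y)\ge\mathbb P(\mathcal G)\log\frac1{\mathbb P_\otimes(\mathcal G)}-\log2\ge\frac k{32}-2 .
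\]

Given a large $\beta$, choose the largest even $b$ satisfying \eqref{eq:beta}. Then $k\ge c\sqrt\beta\,(\log\beta)^{-9/2}$, which proves the theorem for $d=1$. For $d\ge2$, fill the box with parallel, noninteracting copies of the chain. Each copy contributes one edge to $\partial A$, and mutual information is additive over tensor products.\qed

\section{Proof of Theorems \ref{thm:3} and \ref{thm:4}}\label{sec:rank}

\subsection{Proof of Theorem \ref{thm:3}}

By Theorem~\ref{thm:1}, we have $(\beta M/\Gamma)^{1/3}\le C\sqrt\beta$. For $\alpha\le1/3$, the bound on $\mathcal E_\alpha=(1-\alpha)^{-1}\log\sum_js_j^{2\alpha}$ therefore follows from \eqref{eq:renyi}. It extends to $1/3<\alpha\le1$ because $\mathcal E_\alpha$ is nonincreasing in $\alpha$.

For the second assertion, take
\[
\ell=\Big\lceil(8\beta M/\Gamma)^{1/3}+(16\beta L)^{1/3}+\sqrt L\,\Big\rceil
\]
in \eqref{eq:key}. This gives $\varepsilon(N_\ell)\le3\ee^{-L\Gamma}=\epsilon$. Since $\log N_\ell=C_2\ell\Gamma$, the operator provided by \eqref{eq:tail} has the required rank.\qed

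\subsection{Proof of Theorem \ref{thm:4}}

We use the following result of Verstraete and Cirac \cite[Lemma 1]{VC}. Suppose that, for a unit vector on a chain, the squares of the Schmidt coefficients beyond the $N$th sum to at most $\delta_i^2$ at the $i$th cut. Then some matrix product vector of bond dimension $N$ lies within distance $(2\sum_i\delta_i^2)^{1/2}$ of it.

Regard $\rho^{1/2}$ as a unit vector in $(\C^{q^2})^{\otimes n}$. Apply Theorem~\ref{thm:3} with accuracy $\epsilon/(5n)$ at each of the $n-1$ cuts, all of which have $\Gamma=1$. We obtain a matrix product operator $K$ with $\|\rho^{1/2}-K\|_2\le\epsilon/3$, whose bond dimension $N$ obeys a bound of the stated form. The operator $K^*K$ is positive semidefinite, has bond dimension at most $N^2$, and satisfies
\[
\|\rho-K^*K\|_1\le\|\rho^{1/2}-K\|_2\,(1+\|K\|_2)\le\epsilon .
\]
This proves Theorem~\ref{thm:4}.\qed

\section{Conclusion}\label{sec:conclusion}

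Fix the dimension $d$, and fix $R$ and $q$ at least as large as in Theorem~\ref{thm:2}. For large $\beta$, our results give
\[
\frac{c\sqrt\beta}{(\log\beta)^{9/2}}\ \le\ \sup_{\Lambda,H,A}\frac{I(A:B)}{|\partial A|}\ \le\ C\sqrt\beta .
\]
The optimal exponent in the thermal area law is thus $\gamma_c=1/2$, and \eqref{eq:question} holds at this exponent. The same upper bound applies to the entanglement of purification and of formation. We have not determined whether the logarithmic factor in the lower bound can be removed at fixed local dimension. Our approximations also depend on the product majorant $\sigma$, and we do not give an efficient algorithm for constructing them.

\end{document}
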